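\documentclass[reqno,11pt]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\newcommand{\E}{\mathrm{e}}
\newcommand{\runinhead}[1]{\vspace{3mm}\noindent\textbf{#1}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{ass}[theorem]{Assumption}

\newcommand{\1}{\mathbf{1}}
\newcommand{\zd}{\mathbb{Z}^d}
\newcommand{\rd}{\mathbb{R}^d}
\newcommand{\ee}{\mathbb{E}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\chid}{\chi^{\mathrm{d}}}
\newcommand{\norm}[1]{\Vert{#1}\Vert}

\numberwithin{equation}{section}

\begin{document}

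\title[Moderate Deviations of the Range]{The Range of a Transient Random Walk:\\ Exact Downward Moderate Deviations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{quote}
{\it Abstract.} We find the logarithmic asymptotics, with exact constant, of the probability that the range of a simple random walk in dimension $d\ge3$ falls short of its mean by~$\zeta$. The result holds for all~$\zeta$ that are much larger than the standard deviation and much smaller than the mean. There are three phases. Below a critical scale the tail is Gaussian. Above it, the rate is given by a variational formula, which reduces to a Gagliardo--Nirenberg constant in $d=3$ and to the Sobolev constant in $d=4$. On the critical scale both effects contribute, and we locate the point at which the Gaussian law breaks down. The proof bounds the probability by a variational formula on the lattice and passes to the continuum by finite elements.
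\end{quote}

\bigskip

\noindent{\it MSC 2020.} 60F10, 60G50, 82B41.

\noindent{\it Keywords and phrases.} Range of random walk, moderate deviations, variational formulas, Sobolev inequality, finite elements.

\section{Introduction}

Let $(S_k)_{k\ge0}$ be the discrete-time simple random walk on $\zd$, $d\ge3$, started at~$x$ under~$\pp_x$, and let $\pp=\pp_0$. We write $\cR[s,t]=\{S_s,\dots,S_t\}$ and study the range and its deficit,
$$
R_n=|\cR[0,n]|,\qquad D_n=\ee R_n-R_n .
$$
If $\gamma\in(0,1)$ denotes the probability of never returning to the origin, then $R_n/n\to\gamma$ in probability \cite{DE51}. By \cite{JO68,JP71}, there is $\sigma=\sigma(d)\in(0,\infty)$ such that
\begin{equation}\label{variance}
v_n:=\operatorname{Var}R_n\sim\begin{cases}\sigma^2n\log n&\text{if }d=3,\\ \sigma^2 n&\text{if }d\ge4.\end{cases}
\end{equation}
Our aim is to identify the asymptotics of $\log\pp(D_n\ge\zeta)$ in the whole moderate regime $\sqrt{v_n}\ll\zeta\ll n$.

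Deviations of order~$n$ are well understood. Van den Berg, Bolthausen and den Hollander \cite{BBH01} found their exact rate for the Wiener sausage, and Phetpradap \cite{P11} did so for the random walk. Moderate deviations of the planar range are treated in \cite{BCR09}. For transient walks, Chen \cite[Chapter~8]{C10} proved that the tail is Gaussian in $d=3$ if $\zeta\ll\sqrt n(\log n)^{3/4}$, and he conjectured that a rate proportional to $(\zeta^2/n)^{1/3}$ takes over above this scale. The closest results to ours are due to Asselah and Schapira \cite{AS17,AS21}. Up to logarithmic factors in the thresholds, they show for $d\ge5$ that the tail is Gaussian below $n^{d/(d+2)}$ and has a rate of order $\zeta^{1-2/d}$ above, and they obtain the order $(\zeta^2/n)^{1/3}$ in $d=3$ above~$n^{5/7}$. To our knowledge, the following remained open: the order in $d=3$ between $\sqrt n(\log n)^{3/4}$ and $n^{5/7}$, the order in $d=4$ without logarithmic loss, the constant in the non-Gaussian phase in every dimension, and the transition between the phases. We settle all of these by one formula. For parallel questions on the capacity of the range, see \cite{AP25}.

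A deficit can be produced in two ways. The walk may make slightly more short loops all along its path, at a Gaussian price. It may also fold, so that its local times follow a macroscopic profile, at a price that is concave in the deficit. We show that these two prices simply add.

Our scheme is the one that K\"onig and Schmidt \cite{KS12} used for the accelerated parabolic Anderson model (see also \cite{BK12}). One first proves an upper bound in terms of an $n$-dependent variational formula on the lattice. Then one shows by finite element interpolation that this formula approaches a continuous one. No compactness of the rescaled profiles is needed, which matters in $d=4$, where the continuous formula is scale invariant. In \cite{KS12}, the lattice bound comes from an estimate for the joint density of the local times, whose error term is too large for the centred range. We obtain it instead by cutting time and space, depending on the path, into a polylogarithmic number of pieces.

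Section~\ref{sec_prelim} introduces the scales and the variational formulas. In Section~\ref{sec_results} we describe the phases, first informally and then as a theorem, and we state the variational convergence, which is proved in Section~\ref{sec_vario_proof}. Section~\ref{sec_decomp} separates the Gaussian part of the deficit from the folded part. The upper and the lower bound are proved in Sections~\ref{sec_upper} and~\ref{sec_lower}.

\section{Assumptions and Preliminaries}\label{sec_prelim}

\subsection{Scales}

All limits refer to $n\to\infty$, and all estimates are claimed for large~$n$ only. We write $f\ll g$ if $f/g\to0$, and $f\asymp g$ if $f/g$ stays in a compact subset of $(0,\infty)$. Positive constants $c,C$ may change from line to line and never depend on~$n$.

\begin{ass}\label{ass}
The sequence $\zeta=\zeta_n$ satisfies $\sqrt{v_n}\ll\zeta\ll n$.
\end{ass}

We define an exponent~$a$, a speed $b=b_n(\zeta)$ and a length~$\alpha$ by
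$$
\begin{array}{llll}
a=2/3,&b_n(y)=(y^2/n)^{1/3},&\alpha=\sqrt{n/b}&\quad\text{if }d=3,\\[1mm]
a=1-2/d,&b_n(y)=y^{1-2/d},&\alpha=\zeta^{1/d}&\quad\text{if }d\ge4.
\end{array}
$$
Thus $b_n(r\zeta)=r^ab$. In all dimensions,
\begin{equation}\label{scales}
\zeta=b^2\alpha^{4-d},\qquad b\alpha^2\le n,\qquad \alpha\ge n^{1/(2d)},\qquad 1\ll b\ll\zeta .
\end{equation}
We also put
$$
\beta=\min\{b,\zeta^2/v_n\}\to\infty,\qquad L=\log b .
$$
In $d=3$ we have $(\log n)^{1/3}\ll b\ll n^{1/3}$, and in $d\ge4$ we have $b\ge n^{1/4}$. Hence
\begin{equation}\label{logs}
\log\log n\le CL\quad\text{for all }d,\qquad \log n\le CL\quad\text{for }d\ge4 .
\end{equation}

\subsection{Variational Formulas}

Let $\mathsf P$ be the transition operator of the walk and $(\cdot\,,\cdot)$ the inner product of $\ell^2(\zd)$. The Dirichlet form is
$$
\cE(\phi)=(\phi,\phi-\mathsf P\phi)=\frac1{2d}\sum_{\{x,y\}\colon|x-y|=1}(\phi(x)-\phi(y))^2 .
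$$
The function
$$
\Psi(u)=u-1+\E^{-u},\qquad u\ge0,
$$
is convex and increasing. It satisfies $c\min\{u,u^2\}\le\Psi(u)\le\min\{u,u^2/2\}$, and $\Psi(tu)\le t^2\Psi(u)$ for $t\ge1$. Our discrete formula is
\begin{equation}\label{chid}
\chid_n(y)=\inf\Big\{\cE(\phi)\colon \norm\phi_2^2\le n,\ \sum_{x\in\zd}\Psi(\gamma\phi(x)^2)\ge y\Big\}.
\end{equation}
Our continuous formula is
\begin{equation}\label{chic}
\chi=\inf\Big\{\frac1{2d}\int_{\rd}|\nabla g|^2\colon g\in\cG,\ N(g)\ge1\Big\},
\end{equation}
where
$$
\begin{array}{lll}
\cG=\{g\in\mathrm H^1(\mathbb R^3)\colon\norm g_2\le1\},&N(g)=\frac12\gamma^2\int g^4&\quad\text{if }d=3,\\[1mm]
\cG=\mathrm H^1(\rd),&N(g)=\int\Psi(\gamma g^2)&\quad\text{if }d\ge4.
\end{array}
$$
By dilation, the constraint $N(g)\ge r$ gives the value $\chi r^a$. Up to normalisation, these formulas appear in \cite{BBH01}, where they describe the large deviation rate function near its zero.

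We have $\chi\in(0,\infty)$. For $d\ge4$ this follows from $\Psi(u)\le u^{d/(d-2)}$ and Sobolev's inequality. In low dimensions,
\begin{equation}\label{explicit}
\chi=\frac16\Big(\frac{2}{\gamma^2\mathsf K}\Big)^{2/3}\quad\text{if }d=3,\qquad
\chi=\frac{\pi}{\sqrt3\,\gamma}\quad\text{if }d=4,
\end{equation}
where $\mathsf K$ is the best constant in the inequality $\norm g_4^4\le\mathsf K\norm{\nabla g}_2^3\norm g_2$ on~$\mathbb R^3$. To get the second value, pass from $g$ to $\delta g(\delta\,\cdot)$ and let $\delta\downarrow0$. This shows that $\Psi(u)$ may be replaced by $u^2/2$, and the sharp Sobolev inequality on $\mathbb R^4$ reads $\norm{\nabla g}_2^2\ge(8\pi/\sqrt6)\norm g_4^2$, see \cite{T76}.

\section{Results}\label{sec_results}

\subsection{Three Phases}

After passing to a subsequence, we may and do assume that
$$
\omega=\lim_{n\to\infty}\frac{\zeta^2}{v_nb}\in[0,\infty]
$$
exists. It is positive and finite precisely if $\zeta\asymp\zeta_{\rm c}$, where
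$$
\zeta_{\rm c}=\sqrt n(\log n)^{3/4}\quad\text{if }d=3,\qquad \zeta_{\rm c}=n^{d/(d+2)}\quad\text{if }d\ge4 .
$$
The following pictures describe the strategies behind our lower bound. We make no rigorous claim about the conditioned path.

\runinhead{Phase 1.} $\zeta\ll\zeta_{\rm c}$.\\
The deficit is spread over many short stretches of the path. The rate is $\zeta^2/(2v_n)$.

\runinhead{Phase 2.} $\zeta\asymp\zeta_{\rm c}$.\\
A fraction $r$ of the deficit comes from folding, and the rest is Gaussian. As $\omega$ grows, the optimal $r$ first stays at zero and then jumps to a positive value.

\runinhead{Phase 3.} $\zeta\gg\zeta_{\rm c}$.\\
The whole deficit comes from folding, and the rate is $\chi b$. In $d=3$, the walk stays all the time in a region of diameter~$\alpha$ and visits a vanishing fraction of it. In $d\ge5$, it visits a positive fraction of such a region, which takes only a small part of the time. In $d=4$, all diameters well between $\alpha$ and $\sqrt{n/b}$ are equally good.

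\subsection{Tail Asymptotics}

Here is our main result.

\begin{theorem}[Phase 1 -- Phase 3]\label{main}
Let $d\ge3$ and let Assumption~\textup{\ref{ass}} hold. Then
\begin{equation}\label{mainformula}
-\log\pp(D_n\ge\zeta)\sim\min_{0\le y\le\zeta}\Big\{\frac{(\zeta-y)^2}{2v_n}+\chi\,b_n(y)\Big\}.
\end{equation}
In particular, for $\zeta_{\rm c}\ll\zeta\ll n$,
$$
-\log\pp(D_n\ge\zeta)\sim\begin{cases}
\dfrac16\Big(\dfrac{2}{\gamma^2\mathsf K}\Big)^{2/3}\Big(\dfrac{\zeta^2}n\Big)^{1/3}&\text{if }d=3,\\[3mm]
\dfrac{\pi}{\sqrt3\,\gamma}\sqrt\zeta&\text{if }d=4,\\[3mm]
\chi\,\zeta^{1-2/d}&\text{if }d\ge5.
\end{cases}
$$
\end{theorem}

The right-hand side of \eqref{mainformula} is of order~$\beta$. It is asymptotic to $\zeta^2/(2v_n)$ if $\omega=0$, to $\chi b$ if $\omega=\infty$, and otherwise to
\begin{equation}\label{crossover}
b\min_{0\le r\le1}\Big\{\frac\omega2(1-r)^2+\chi r^a\Big\}.
\end{equation}
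The point $r=0$ is a minimiser if and only if $\omega r^{1-a}(2-r)\le2\chi$ on $[0,1]$. Maximising the left-hand side gives the exact extent of the Gaussian law.

\begin{corollary}
Put $r_*=1/2$ if $d=3$ and $r_*=4/(d+2)$ if $d\ge4$. Then
$$
-\log\pp(D_n\ge\zeta)\sim\frac{\zeta^2}{2v_n}\qquad\Longleftrightarrow\qquad\omega\le\omega_*:=\frac{2\chi}{r_*^{1-a}(2-r_*)}.
$$
At $\omega=\omega_*$, the minimiser in \eqref{crossover} jumps from $0$ to~$r_*$.
\end{corollary}

Formulas of the type \eqref{crossover} are familiar from sums of independent variables with stretched exponential tails \cite{N69} and from droplet formation \cite{BCK02}.

\subsection{Variational Convergence}

The constant $\chi$ enters the upper bound only through the following statement.

\begin{proposition}\label{vario}
Under Assumption~\textup{\ref{ass}}, we have $\chid_n(r\zeta)\sim\chi r^ab$ for every fixed $r>0$.
\end{proposition}

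\section{Proof of Variational Convergence (Proposition~\textup{\ref{vario}})}\label{sec_vario_proof}

Since $r\zeta$ also satisfies Assumption~\ref{ass}, we may take $r=1$. For the upper bound, choose an almost optimal $g\in C_{\rm c}^\infty(\rd)$ that satisfies the constraints in \eqref{chic} strictly, and put $\phi=(b\alpha^{2-d})^{1/2}g(\cdot/\alpha)$. The factor $b\alpha^{2-d}$ equals one if $d\ge4$, and it equals $\zeta/n\to0$ if $d=3$. By \eqref{scales} and convergence of Riemann sums, $\phi$ is admissible in \eqref{chid}, and $\cE(\phi)\sim\frac b{2d}\int|\nabla g|^2$.

For the lower bound, let $\phi$ be admissible with $\cE(\phi)\le\chi b$. We interpolate as in \cite[Section~4]{KS12}. Split each cube $z+[0,1]^d$ into the $d!$ simplices with vertices $z,z+e_{i_1},\dots,z+e_{i_1}+\dots+e_{i_d}$, where $(i_1,\dots,i_d)$ is a permutation. Let $g$ be the continuous extension of~$\phi$ that is affine on each simplex. On a simplex, $\partial_ig$ is the increment of $\phi$ along the edge of direction~$e_i$. Summing over $z$ and the permutations gives
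$$
\frac1{2d}\int|\nabla g|^2=\cE(\phi),\qquad \norm{g-\phi(\lfloor\cdot\rfloor)}_2^2\le d\int|\nabla g|^2\le Cb .
$$
The interpolations of the functions $\1_{\{z\}}$ form a partition of unity, and each has integral one. Hence $\norm g_2^2\le\norm\phi_2^2\le n$ by Jensen's inequality. The map $s\mapsto\sqrt{\Psi(\gamma s^2)}$ is Lipschitz, because $\Psi'(u)\le\min\{1,u\}$. The triangle inequality in $\mathrm L^2$ therefore yields
$$
\int\Psi(\gamma g^2)\ge\big(\sqrt\zeta-C\sqrt b\big)^2=(1-o(1))\zeta .
$$
The function $\tilde g=(b\alpha^{2-d})^{-1/2}g(\alpha\,\cdot)$ thus lies in $\cG$ and has $N(\tilde g)\ge1-o(1)$; in $d=3$ we use $\Psi(u)\le u^2/2$ here. Consequently $\cE(\phi)=\frac b{2d}\int|\nabla\tilde g|^2\ge(1-o(1))\chi b$. \qed

\section{Decomposition of the Range}\label{sec_decomp}

We call a sequence of events \emph{negligible} if, for every $M$, its probability is eventually at most $\E^{-Mb}$.

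\subsection{Occupation Estimates}

The letter $s$ will run through the powers of two, and $\cQ_s$ denotes the set of dyadic cubes $(sz+[0,s)^d)\cap\zd$, $z\in\zd$. For $W\colon\zd\to[0,\infty)$ and $1\le t\le\infty$, put $\Gamma_t(W)=\sup_x\ee_x\sum_{0\le k\le t}W(S_k)$. By the Markov property, the $q$-th moment of this sum is at most $q!\,\Gamma_t(W)^q$. This gives Khas'minskii's lemma:
\begin{equation}\label{khas}
\Gamma_t(W)\le\tfrac12\qquad\Longrightarrow\qquad\sup_x\ee_x\exp\Big(\sum_{0\le k\le t}W(S_k)\Big)\le2 .
\end{equation}
We apply the standard bound $\pp(S_k=x)\le Ck^{-d/2}\E^{-c|x|^2/k}$ for $s^2\le k<4s^2$ and obtain
\begin{equation}\label{green}
\Gamma_t(W)\le C\sum_{s\le\sqrt t}s^{2-d}\sup_{Q\in\cQ_s}\sum_{x\in Q}W(x).
\end{equation}
In particular $\Gamma_\infty(\1_U)\le C|U|^{2/d}$ for finite $U$, so that
\begin{equation}\label{occupation}
\sup_x\pp_x\big(\#\{k\colon S_k\in U\}\ge y\big)\le2\exp\big({-}cy|U|^{-2/d}\big).
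\end{equation}

We need a rough bound for the intersection of two ranges. Estimates of this kind are known, see \cite{KMSS94} and \cite{C10}; we include the short proof. Put $w_t=\sqrt t$ if $d=3$, and $w_t=L^2$ if $d\ge4$.

\begin{lemma}\label{intersection}
Let $J$ be the number of common sites of two independent walks of length at most $t$, where $1\le t\le n$. Then $\pp(J>y)\le C\exp(-c(y/w_t)^a)$ for all $y>0$.
\end{lemma}

\begin{proof}
Let $A$ be the range of the first walk and let $x\ge1$. For $s\le\sqrt t$, the expected number of cubes of $\cQ_s$ that meet $A$ is at most $Ct/s^2$. We apply \eqref{occupation} at the hitting time of each cube and sum over cubes and scales. With probability at least $1-C\E^{-x}$, we get for all $s\le\sqrt t$ and $Q\in\cQ_s$
$$
|A\cap Q|\le\min\big\{s^d,\ t+1,\ Cs^2(x+2\log(t/s^2))\big\}.
$$
On this event, \eqref{green} gives $\Gamma_t(\1_A)\le C\sqrt{tx}$ if $d=3$. If $d\ge4$, we use \eqref{logs} and $\min\{s^2,s^{4-d}y\}\le y^{2/(d-2)}$ to get $\Gamma_t(\1_A)\le CL^2x^{2/(d-2)}$. Given $A$, \eqref{khas} shows that $J\le2x\Gamma_t(\1_A)$ with probability at least $1-2\E^{-x}$. Hence $\pp(J>Cw_tx^{1/a})\le C\E^{-x}$.
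\end{proof}

We will truncate such variables. Suppose that $\pp(|X|>y)\le C\exp(-c(y/w)^{a'})$ for all $y>0$, with $a'\in(0,1]$, and that $|\theta|H\le\frac c2(H/w)^{a'}$. Then $\bar X=X\1_{\{|X|\le H\}}$ satisfies $|\theta\bar X|\le\frac c2(|X|/w)^{a'}$, and so
\begin{equation}\label{truncation}
\ee\big[|\bar X|^q\E^{|\theta\bar X|}\big]\le Cw^q,\qquad q=0,1,2,3 .
\end{equation}

\subsection{Blocks and Cuts}

We divide time into $m$ blocks of odd length~$\tau$. If $d=3$, let $m=\lceil b^2(\log n)^{10}\rceil$ and let $\tau$ be an odd integer closest to $n/m$. If $d\ge4$, let $\tau$ be an odd integer closest to $\alpha$ and let $m=\lceil n/\tau\rceil$. In both cases $|n-m\tau|=o(\zeta)$, hence $|D_n-D_{m\tau}|=o(\zeta)$. Such a change does not affect \eqref{mainformula}, so we assume that $n=m\tau$. We have
\begin{equation}\label{blockscales}
\tau\to\infty,\qquad \log m\le CL,\qquad \alpha^2/\tau\ge(\log n)^{10},\qquad mv_\tau\le(1+o(1))v_n .
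\end{equation}
If $\omega<\infty$, then even $mv_\tau\sim v_n$; in $d=3$ this holds because then $b^2=O(\log n)$.

We use the bisection of Le Gall \cite{LG86}. Call each $p\in\{1,\dots,m-1\}$ a \emph{cut}. Its \emph{level} is the largest $l$ such that $2^l$ divides $p$, and we put
$$
J_p=\big|\cR[(p-2^l)\tau,p\tau]\cap\cR[p\tau,((p+2^l)\wedge m)\tau]\big| .
$$
We call $p$ an \emph{ancestor} of the cuts in $(p-2^l,p+2^l)$. There are at most $CL$ levels. Level $l$ has at most $m2^{-l}$ cuts, the corresponding $J_p$ are independent, and Lemma~\ref{intersection} applies to them with $t=2^l\tau$. With $B_j=|\cR[(j-1)\tau,j\tau]|$ and $\xi_j=\ee B_j-B_j$, inclusion--exclusion gives
\begin{equation}\label{legall}
R_n=\sum_{j=1}^mB_j-\sum_pJ_p,\qquad D_n=\sum_{j=1}^m\xi_j+\sum_p(J_p-\ee J_p).
\end{equation}

Let $H=\zeta/L^{6d}$, and call $p$ \emph{heavy} if $J_p>H$. For a deterministic set $\cV$ of cuts, define
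$$
\bar J_p=J_p\1_{\{J_p\le H\}},\qquad Z_\cV=\sum_{p\in\cV}(\bar J_p-\ee\bar J_p),\qquad Y=\sum_{p\text{ heavy}}J_p .
$$
The next lemma says that only the heavy cuts matter and that there are few of them.

\begin{lemma}\label{cuts}
\begin{enumerate}
\item[\textup{(a)}] For all $\eps,M>0$, eventually $\pp(|Z_\cV|>\eps\zeta)\le\E^{-M\beta}$, uniformly in~$\cV$.
\item[\textup{(b)}] We have $\ee Y=o(\zeta)$. Outside a negligible event, at most $CL^{6d+4}$ cuts are heavy.
\end{enumerate}
\end{lemma}

\begin{proof}
Note that $(\zeta/w_n)^a\ge b/L^2$ and $6d(1-a)\ge6$. Thus $(H/w_n)^a/H\ge L^4b/\zeta$, and \eqref{truncation} applies to each $J_p$ if $|\theta|\le L^3b/\zeta$. For such $\theta$ and a cut of level $l$, it gives $\log\ee\exp(\theta(\bar J_p-\ee\bar J_p))\le C\theta^2w_{2^l\tau}^2$. Now take $\theta=\pm M'\beta/\zeta$ with $M'$ fixed. H\"older's inequality across the levels yields
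$$
\log\ee\,\E^{\theta Z_\cV}\le CL^2\theta^2\max_l\,m2^{-l}w^2_{2^l\tau}\le C\beta\times\begin{cases}L^2n\beta/\zeta^2&\text{if }d=3,\\ L^6m\beta/\zeta^2&\text{if }d\ge4.\end{cases}
$$
This is $o(\beta)$, because $n\beta/\zeta^2\le b^{-2}$ in the first case and $m\beta/\zeta^2\le C/\tau$ in the second. Since $M'$ is arbitrary, Markov's inequality proves~(a).

Next, $\pp(J_p>H)\le C\exp(-cb/L^{6d+2})$, and $\ee[J_p;J_p>H]$ is at most $w_n\le\zeta$ times a bound of the same form. As $m\le\E^{CL}$, we get $\ee Y=o(\zeta)$. By independence and a union bound, a given level has more than $L^{6d+3}$ heavy cuts with probability at most $\E^{-cbL}$.
\end{proof}

The blocks will produce the Gaussian term. Put $\theta_0=b/\zeta$.

\begin{lemma}\label{blocks}
There are centred i.i.d.\ variables $\eta_j$, where $\eta_j$ is a function of $B_j$ and $|\eta_j|\le Cn$, with the following properties. Outside a negligible event, $|\sum_j(\xi_j-\eta_j)|\le1$. Furthermore, $\ee\eta_1^2\sim v_\tau$, and for each $M>0$
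\begin{equation}\label{third}
\theta_0\,\ee\big[|\eta_1|^3\E^{M\theta_0|\eta_1|}\big]=o(v_\tau).
\end{equation}
\end{lemma}

\begin{proof}
For $d\ge4$ take $\eta_j=\xi_j$, and note that $\theta_0|\xi_j|\le\tau/\alpha^2\to0$.

For $d=3$, apply the bisection inside one block, down to intervals of length one. This writes $\xi_1$ as a sum over at most $C\log n$ levels. Level $l$ is a sum of at most $\tau2^{-l}$ independent centred variables, with $\mathrm L^q$-norms at most $Cq^{3/2}2^{l/2}$. For independent centred $X_i$ and $q\ge2$, the Marcinkiewicz--Zygmund inequality gives $\norm{\sum X_i}_q^2\le Cq\sum\norm{X_i}_q^2$. Hence $\norm{\xi_1}_q\le Cq^2w$ with $w=\sqrt\tau\log n$, that is,
$$
\pp(|\xi_1|>y)\le C\exp\big({-}c(y/w)^{1/2}\big).
$$
Let $\eta_j$ be $\xi_j\1_{\{|\xi_j|\le\zeta\}}$ minus its mean. Since $(\zeta/w)^{1/2}\ge cb^{5/4}(\log n)^2$, the event $\{\max_j|\xi_j|>\zeta\}$ is negligible, and the truncation changes the first two moments by less than any power of~$1/n$. Finally, \eqref{truncation} applies with truncation level $\zeta$ and $\theta=M\theta_0$. It bounds the left-hand side of \eqref{third} by $C\theta_0w^3\le C\tau/(\log n)^2$.
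\end{proof}

For $0\le\theta=O(\theta_0)$, put $\rho=\E^{\theta\eta_1}/\ee\,\E^{\theta\eta_1}$. This is a density for the first block, invariant under translation, time reversal and $S\mapsto-S$. Let $\pp^\theta$ be the law under which the increments of the blocks are independent, each block having density~$\rho$, and let $\nu$ be the law of $S_\tau$ under $\pp^\theta$. By Jensen's inequality, \eqref{third} implies $\theta_0^2v_\tau\to0$. Taylor expansion then gives
\begin{equation}\label{tilt}
\begin{gathered}
\log\ee\,\E^{\theta\eta_1}=(1+o(1))\tfrac12\theta^2v_\tau,\qquad \ee[\rho\eta_1]=(1+o(1))\theta v_\tau,\\
\ee[\rho^q\eta_1^2]=O(v_\tau)\quad\text{and}\quad\norm{\rho-1}_q\to0\quad\text{for each }q\ge1 .
\end{gathered}
\end{equation}

\section{Proof of the Upper Bound (Theorem~\textup{\ref{main}})}\label{sec_upper}

Let $s_0$ be the largest power of two not exceeding $\alpha/L^4$, let $s_1$ be the smallest one exceeding $b\sqrt n$, and put $\Lambda=[-s_1,s_1)^d\cap\zd$. By \eqref{blockscales},
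\begin{equation}\label{sides}
\tau\ll s_0^2,\qquad s_1^2/\tau\le\E^{CL}.
\end{equation}
Let $\mathfrak P$ be the set of partitions of $\Lambda$ into at most $L^{12d+6}$ dyadic cubes of side length at least~$s_0$. Then $|\mathfrak P|=\E^{o(b)}$. With $\ell(U)=\#\{0\le k<n\colon S_k\in U\}$, we define
$$
\Phi_\cP=\sum_{Q\in\cP}|Q|\,\Psi\Big(\frac{\gamma\ell(Q)}{|Q|}\Big),\qquad\cP\in\mathfrak P .
$$
The upper bound rests on two propositions.

\begin{proposition}\label{coarse}
Let $\eps>0$. Outside a negligible event, $\cR[0,n]\subseteq\Lambda$, and $Y\le(1+\eps)\Phi_\cP+\eps\zeta$ for some $\cP\in\mathfrak P$.
\end{proposition}

\begin{proposition}\label{ldp}
Let $r>0$ and $0\le\theta=O(\theta_0)$. Then, uniformly in $\cP\in\mathfrak P$,
$$
\pp^\theta\big(\Phi_\cP\ge r\zeta,\ S_n\in\Lambda\big)\le\exp\big({-}\chi r^ab+o(b)\big).
$$
\end{proposition}

Let us first see how they imply the upper bound in Theorem~\ref{main}. Write $G=\sum_j\eta_j$. We change the measure, use \eqref{blockscales} and \eqref{tilt}, sum over $\cP$, and let $\eps\downarrow0$. For fixed $r,M>0$, any $z\ge0$ and $0\le\theta=O(\theta_0)$, this gives
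\begin{align}
\pp(G\ge z)&\le\exp\big({-}\theta z+(1+o(1))\tfrac12\theta^2v_n\big),\label{onlyG}\\
\pp(Y\ge r\zeta)&\le\exp\big({-}\chi r^ab+o(b)\big),\label{onlyY}\\
\pp(G\ge z,\,Y\ge r\zeta)&\le\exp\big({-}\theta z+(1+o(1))\tfrac12\theta^2v_n-\chi r^ab+o(b)\big)+\E^{-Mb}.\label{both}
\end{align}
By \eqref{legall} and Lemmas~\ref{cuts} and~\ref{blocks}, we have $D_n\le G+Y+\eps\zeta$ with probability at least $1-\E^{-M\beta}$. It remains to estimate $\pp(G+Y\ge(1-\eps)\zeta)$.

If $\omega=0$, then $\beta\ll b$ and \eqref{onlyY} rules out $Y\ge\eps\zeta$. We apply \eqref{onlyG} with $z=(1-2\eps)\zeta$ and $\theta=z/v_n$.

If $\omega=\infty$, then \eqref{onlyG} with $\theta=M\theta_0$, $M$ arbitrary, shows that $\{G\ge\eps\zeta\}$ is negligible. We apply \eqref{onlyY} with $r=1-2\eps$.

If $0<\omega<\infty$, we cover the event by $\{G\ge(1-2\eps)\zeta\}$, $\{Y\ge(1-2\eps)\zeta\}$ and the finitely many events $\{G\ge(1-2\eps-r)\zeta,\,Y\ge r\zeta\}$ with $r\in\eps\mathbb Z\cap(0,1-2\eps)$. We apply \eqref{onlyG}--\eqref{both} with $\theta=z/v_n$ and arrive at \eqref{crossover}, up to an error that is a small multiple of~$b$.

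In each case, letting $\eps\downarrow0$ finishes the proof of the upper bound.

\subsection{Proof of Proposition~\ref{coarse}}

We take $\eps$ small and prove the claim with $C\eps$ in place of~$\eps$. By Hoeffding's maximal inequality, the walk leaves $\Lambda$ by time $n$ with probability at most $C\E^{-cb^2}$.

\runinhead{Step 1.} We choose the partition of space. Put
$$
\kappa=\frac{\zeta}{bL^3}=\frac{b\alpha^{4-d}}{L^3},\qquad\kappa_s=\kappa\min\{1,\sqrt{s/s_0}\}.
$$
Call a set $A\subseteq\Lambda$ \emph{$\cP$-sparse} if $|A\cap Q'|\le\kappa_ss^{d-2}$ for every $s$ and every $Q'\in\cQ_s$ that is contained in a cube of~$\cP$. We claim that, outside a negligible event, $\cR[0,n]$ is $\cP$-sparse for some $\cP\in\mathfrak P$.

Call a cube $Q\in\cQ_s$ in $\Lambda$ \emph{dense} if $|\cR[0,n]\cap Q|>\kappa_ss^{d-2}$. First let $s\le s_0$. If $d\ge4$, no such cube is dense, because $s^2\le\kappa_s$. If $d=3$, then $\kappa/s_0\ge bL$, and by \eqref{occupation} the probability that one of them is dense is at most
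$$
\sum_{s\le s_0}\E^{CL}(s_0/s)^3\exp\big({-}cbL\sqrt{s_0/s}\big),
$$
which is negligible.

Now let $s>s_0$. If a dense cube of side length $s$ can exist, then
$$
\kappa s^{d-4}=bL^{-3}(s/\alpha)^{d-4}\ge bL^{-4d}.
$$
For $d\ge4$ this follows from $s>\alpha/L^4$. For $d=3$ it follows from $\kappa s\le n+1$, which forces $s\le2\alpha L^3$. Let $N_0=\lceil L^{12d+3}\rceil$. By \eqref{occupation}, $N_0$ given cubes of $\cQ_s$ are all dense with probability at most
$$
2\exp\big({-}cN_0^{1-2/d}\kappa s^{d-4}\big)\le2\E^{-cbL}.
$$
There are $\E^{o(b)}$ choices of these cubes and at most $CL$ values of $s$. So, outside a negligible event, at most $CLN_0$ cubes are dense.

Start from the $2^d$ cubes of side length $s_1$, and keep subdividing each cube that is dense or contains a dense cube. This ends with at most $CL^2N_0$ cubes, all of side length at least $s_0$, and proves the claim.

\runinhead{Step 2.} We show that a sparse set acts on the walk like its average. Let $A$ be $\cP$-sparse, let $u_Q=|A\cap Q|/|Q|$, and choose signs $\varsigma_Q\in\{-1,1\}$. Put
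\begin{equation}\label{potential}
V=\vartheta\sum_{Q\in\cP}\big(\varsigma_Q(\1_A-u_Q)-\eps u_Q\big)\1_Q,\qquad\vartheta=\frac{b\sqrt L}{\zeta}.
\end{equation}
We claim that, uniformly in all these data, in $x$ and in $t\ge\tau$,
\begin{equation}\label{fk}
\ee_x\Big[\exp\Big(\sum_{0\le k<t}V(S_k)\Big);\,S_t\in\Lambda\Big]\le\E^{CL}.
\end{equation}

The main point is an elementary inequality of Fefferman--Phong type (cf.~\cite{F83}). Let $f\in\ell^2(\zd)$ and $Q\in\cP$. Write $f_Q$ for the mean of $f$ on $Q$, $\cE_Q$ for the part of $\cE$ that comes from edges inside $Q$, and $E_sf$ for the function obtained by averaging $f$ over each cube of~$\cQ_s$. On $Q$, the function $f-f_Q$ is the sum of $E_sf-E_{2s}f$ over all $s$ smaller than the side length of~$Q$. By Poincar\'e's inequality, this term has $\ell^2(Q)$-norm at most $Cs\,\cE_Q(f)^{1/2}$. It is constant on the cubes of $\cQ_s$, where $A$ has density at most $\kappa_s/s^2$. Since $\sum_{s\le s_1}\sqrt{\kappa_s}\le CL\sqrt\kappa$, we obtain
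$$
\sum_{x\in Q}(\1_A+u_Q)(f-f_Q)^2\le C\kappa L^2\cE_Q(f).
$$
The term with $u_Q$ is covered by Poincar\'e's inequality on $Q$ itself. As $\1_A-u_Q$ has mean zero on $Q$, we may subtract $f_Q^2$ from $f^2$ in the next sum. Using $|f^2-f_Q^2|\le\frac\eps2f_Q^2+(1+\frac2\eps)(f-f_Q)^2$, we get
$$
\Big|\sum_{x\in Q}(\1_A-u_Q)f^2\Big|\le\eps u_Q\sum_{x\in Q}f^2+\frac C\eps\kappa L^2\cE_Q(f).
$$
Since $\vartheta\kappa L^2=L^{-1/2}\to0$, it follows that $(V,f^2)\le\cE(f)$. Thus
$$
(f,\mathsf Pf)\le(1-V,f^2)\le(\E^{-V},f^2).
$$
The operator $\E^{V/2}\mathsf P\E^{V/2}$ is symmetric and has nonnegative entries, so its norm is at most one. As $\norm V_\infty\le3\vartheta\to0$, all powers of $\E^V\mathsf P$ have norm at most two.

We treat the first $\tau$ steps separately. From \eqref{green}, \eqref{sides} and $u_Q\le\kappa/s_0^2$ we get $\Gamma_\tau(|V|)\le C\vartheta\kappa\to0$. By \eqref{khas} and the Cauchy--Schwarz inequality, the function
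$$
\psi(y)=\ee_x\Big[\exp\Big(\sum_{0\le k<\tau}V(S_k)\Big);\,S_\tau=y\Big]
$$
satisfies $\norm\psi_2^2\le2\max_y\pp(S_\tau=y)\le C\tau^{-d/2}$. The left-hand side of \eqref{fk} equals $(\psi,(\E^V\mathsf P)^{t-\tau}\1_\Lambda)\le C\tau^{-d/4}|\Lambda|^{1/2}$. By \eqref{sides}, this proves \eqref{fk}.

\runinhead{Step 3.} We choose the partition of time. Let $t_1<\dots<t_{K-1}$ be the times $p\tau$, where $p$ runs through the heavy cuts and their ancestors, and let $t_0=0$, $t_K=n$. By Lemma~\ref{cuts}(b), we may assume that $K\le CL^{6d+5}$. Put $A_0=\emptyset$, and $A_i=\cR[0,t_i]$ and $\cR_i=\cR[t_{i-1},t_i]$ for $i\ge1$. Stopping the bisection at these cuts shows that the sum of their $J_p$ equals $\sum_i|\cR_i|-R_n$. Hence
\begin{equation}\label{Ycross}
Y\le\sum_{i=1}^K|\cR_i\cap A_{i-1}| .
\end{equation}
There are $\E^{o(b)}$ possibilities for the times $t_i$ and the partition~$\cP$. By a union bound, we may treat both as deterministic from now on and work on the event that $\cR[0,n]$ is $\cP$-sparse.

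Let $\ell_i(U)$ be the number of $k\in[t_{i-1},t_i)$ with $S_k\in U$, and let $u_{i,Q}=|A_i\cap Q|/|Q|$. Fix signs $\varsigma_{i,Q}$. During the $i$-th time interval, use the potential \eqref{potential} with $A=A_{i-1}$; this set is sparse and is known at time~$t_{i-1}$. By the Markov property and \eqref{fk}, the exponential of the accumulated potential has expectation at most $\E^{CLK}$ on our event. We apply Markov's inequality and sum over the $2^{K|\cP|}$ choices of signs. Except with probability $\exp(-\eps b\sqrt L+o(b))$, we get
\begin{equation}\label{replace}
\sum_{i,Q}\big|\ell_i(A_{i-1}\cap Q)-u_{i-1,Q}\,\ell_i(Q)\big|\le\eps\sum_{i,Q}u_{i-1,Q}\,\ell_i(Q)+\eps\zeta .
\end{equation}

\runinhead{Step 4.} We pass from local times to visited sites. Let $\gamma'=(1+\eps)\gamma<1$. Fix $q$ so large that the indicator $I_k$ of the event $\{S_k\notin\cR[k+1,k+q]\}$ has mean less than~$\gamma'$. Then $\ee\,\E^{h(I_k-\gamma')}\le1$ for some fixed $h>0$. Let $(x_k)$ be an adapted sequence with values in $\{0,1\}$. The variable $I_k$ is independent of the past at time $k$ and is known at time $k+q$. So $\exp(h\sum x_k(I_k-\gamma'))$ is a supermartingale along each residue class modulo~$q$, and
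\begin{equation}\label{lastexit}
\pp\Big(\sum_{k<n}x_k(I_k-\gamma')\ge\frac{\eps\zeta}2\Big)\le q\,\E^{-h\eps\zeta/(2q)} .
\end{equation}
This is negligible, since $\zeta\gg b$.

For each $i$, let $\mathcal U_i$ be the family of the disjoint sets $Q\cap A_{i-1}$ and $Q\setminus A_{i-1}$, $Q\in\cP$. Count each site of $\cR_i$ at its last visit $k$ in $[t_{i-1},t_i]$. Then $I_k=1$, unless $k>t_i-q$. There are $4^{K|\cP|}$ ways to select a subfamily of each~$\mathcal U_i$. For each selection, apply \eqref{lastexit}, where $x_k$, for $k\in[t_{i-1},t_i)$, indicates that $S_k$ lies in a selected set of $\mathcal U_i$. As $Kq\ll\zeta$, we find that, outside a negligible event,
\begin{equation}\label{newsites}
\sum_{i=1}^K\sum_{U\in\mathcal U_i}\big(|\cR_i\cap U|-\gamma'\ell_i(U)\big)_+\le\eps\zeta .
\end{equation}

\runinhead{Step 5.} The rest is deterministic. Put
$$
\lambda_{i,Q}=\frac{\gamma'\ell_i(Q)}{|Q|},\qquad\Sigma=\sum_{i,Q}|Q|\,u_{i-1,Q}\lambda_{i,Q}.
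$$
Using \eqref{replace} and \eqref{newsites} for the sets $Q\cap A_{i-1}$, we deduce from \eqref{Ycross} that
\begin{equation}\label{YSigma}
Y\le(1+\eps)\Sigma+2\eps\zeta .
\end{equation}
Using them for the sets $Q\setminus A_{i-1}$, and recalling that $u_{i,Q}\le1$, we obtain
$$
u_{i,Q}\le u_{i-1,Q}+(1-u_{i-1,Q})(\lambda_{i,Q}\wedge1)+e_{i,Q},
$$
with errors $e_{i,Q}\ge0$ such that $\sum_{i,Q}|Q|e_{i,Q}\le\eps\Sigma+2\eps\zeta$.

Let $F(u,\mu)=\mu-(1-u)(1-\E^{-\mu})$. Then $F(0,\mu)=\Psi(\mu)$, $F(u,0)=0$ and $0\le\partial_uF\le1$. For $u\in[0,1]$, $\lambda,\mu\ge0$ and $u'=u+(1-u)(\lambda\wedge1)$, we have
$$
F(u,\lambda+\mu)-u\lambda-F(u',\mu)=(1-u)\big[\lambda-1+\E^{-\lambda-\mu}+(1-\lambda)_+(1-\E^{-\mu})\big]\ge0,
$$
because the bracket equals $\E^{-\mu}\Psi(\lambda)$ for $\lambda\le1$ and is clearly positive for $\lambda>1$. We apply this with $u=u_{i-1,Q}$, $\lambda=\lambda_{i,Q}$ and $\mu=\sum_{i'>i}\lambda_{i',Q}$. The sum over $i$ telescopes and gives
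$$
\sum_iu_{i-1,Q}\lambda_{i,Q}\le\Psi\Big(\sum_i\lambda_{i,Q}\Big)+\sum_ie_{i,Q}.
$$
Hence $(1-\eps)\Sigma\le(1+\eps)^2\Phi_\cP+2\eps\zeta$. Together with \eqref{YSigma}, this is the assertion. \qed

\subsection{Proof of Proposition~\ref{ldp}}

Fix a small $\eps>0$, and put $r'=r(1+\eps)^{-4}$ and $I=(1-\eps)\chi r'^ab$. By Proposition~\ref{vario}, we have $I<\chid_n(r'\zeta)$.

\runinhead{Step 1.} We reduce the claim to a linear functional of the local times. Round each positive $\ell(Q)/(1+\eps)$ down to an integer power of $1+\eps$, and spread the result uniformly over~$Q$. This gives a function $u$ that is constant on the cubes of $\cP$ and vanishes elsewhere. It has at most $(C\log n)^{|\cP|}$ possible values, which is $\E^{o(b)}$ by \eqref{logs}. We may therefore fix~$u$.

Put $W=\Psi'(\gamma u)$. On the event under consideration,
$$
\sum_x\Psi(\gamma u(x))\ge r'\zeta\qquad\text{and}\qquad(W,\ell)\ge(1+\eps)(W,u)>0 .
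$$
By convexity of $\Psi$, every $\phi$ with $(W,\phi^2)\ge(W,u)$ satisfies $\sum_x\Psi(\gamma\phi(x)^2)\ge r'\zeta$. Hence the point $((W,u),n,I)$ does not belong to the set
$$
\big\{x\in\mathbb R^3\colon x_1\le(W,\phi^2),\ x_2\ge\norm\phi_2^2,\ x_3\ge\cE(\phi)\text{ for some }\phi\in\ell^2(\zd)\big\}.
$$
This set is a convex cone, since $\cE(\sqrt{\phi^2+\tilde\phi^2})\le\cE(\phi)+\cE(\tilde\phi)$. By separation, there are $\lambda,\mu,\mu'\ge0$, not all zero, such that
$$
\lambda(W,u)\ge\mu n+\mu'I\qquad\text{and}\qquad\lambda(W,\phi^2)\le\mu\norm\phi_2^2+\mu'\cE(\phi)\quad\text{for all }\phi .
$$
As $W\ne0$, the numbers $\mu$ and $\mu'$ cannot both vanish. We normalise so that $\max\{\mu',\eps\mu n/I\}=1$. Then $V=\lambda W\ge0$ satisfies
\begin{equation}\label{form}
(V,\phi^2)\le\cE(\phi)+\mu\norm\phi_2^2\quad\text{for all }\phi,\qquad\mu n\le I/\eps,
\end{equation}
and our event implies that
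\begin{equation}\label{linear}
(V,\ell)\ge(1+\eps)(\mu n+\mu'I)\ge\mu n+I .
\end{equation}
Testing \eqref{form} with the Dirichlet ground states of the cubes of $\cP$ shows that $V\le\mu+C/s_0^2$. By \eqref{scales} and \eqref{sides}, $\tau\norm V_\infty\to0$, uniformly in $u$ and~$\cP$.

\runinhead{Step 2.} We bound the transfer operator of one tilted block. With $\delta=\eps^2$, let
$$
U=\frac{1-\delta}2\sum_{0\le k<\tau}\big(V(S_k)+V(S_{k+1})\big),\qquad\mathsf T(x,y)=\ee_x\big[\rho\,\E^U;\,S_\tau=y\big].
$$
By time reversal, $\mathsf T$ is symmetric. We claim that $\norm{\mathsf T}\le1+\tau\mu$.

Let $f\ge0$. We have $\E^U-1\le(1+o(1))U$ and $2f(S_0)f(S_\tau)\le f(S_0)^2+f(S_\tau)^2$. Fixing the increments of the walk and summing over its starting point, we get
\begin{equation}\label{Tform}
(f,\mathsf Tf)\le(f,\nu*f)+(1-\delta+o(1))\,\tau\sup_{z\in\zd}\big(V,f(\cdot+z)^2\big).
\end{equation}
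Write $f=f_1+f_2$, where $f_1$ contains the frequencies $k\in[-\pi,\pi]^d$ with $\tau|k|^2\le\delta'$, and $\delta'>0$ is small and fixed. The right-hand side of \eqref{form} is translation invariant. So the last term in \eqref{Tform} is at most
$$
(1-\delta/2)\,\tau\big(\cE(f_1)+\mu\norm f_2^2\big)+o(1)\norm{f_2}_2^2 .
$$

Now let $\varphi(k)=\frac1d\sum_i\cos k_i$. Recall that $\nu$ is symmetric and that $\norm{\rho-1}_2\to0$. For $\tau|k|^2\le\delta'$, the inequality $1-\cos y\ge y^2/2-y^4/24$ yields
$$
1-\hat\nu(k)\ge(1-C\delta'-o(1))\frac{\tau|k|^2}{2d}\ge(1-\delta/2)\,\tau(1-\varphi(k)).
$$
For the other frequencies, $\hat\nu(k)\le\varphi(k)^\tau+o(1)\le1-c$, because $\tau$ is odd. Therefore
$$
(f,\nu*f)\le\norm f_2^2-(1-\delta/2)\tau\cE(f_1)-c\norm{f_2}_2^2 .
$$
Adding the two bounds gives $(f,\mathsf Tf)\le(1+\tau\mu)\norm f_2^2$, and the claim follows.

\runinhead{Step 3.} By the Cauchy--Schwarz inequality, $\norm{\mathsf T(0,\cdot)}_2^2\le C\tau^{-d/2}$. Hence
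$$
\ee^\theta\big[\E^{(1-\delta)(V,\ell)};\,S_n\in\Lambda\big]\le C\big(\mathsf T(0,\cdot),\mathsf T^{m-1}\1_\Lambda\big)\le\E^{CL+\mu n}.
$$
Since $\delta\mu n\le\eps I$, the intersection of \eqref{linear} with $\{S_n\in\Lambda\}$ has $\pp^\theta$-probability at most $\exp(CL-(1-2\eps)I)$. It remains to let $\eps\downarrow0$. \qed

\section{Proof of the Lower Bound (Theorem~\textup{\ref{main}})}\label{sec_lower}

Let $r=0$ if $\omega=0$, let $r=1$ if $\omega=\infty$, and let $r$ be a minimiser in \eqref{crossover} otherwise. Put $z=(1-r)\zeta$ and $\theta=z/v_n$. Then $\theta=O(\theta_0)$ and $\theta\zeta=O(\beta)$. If $\theta\ne0$, then $mv_\tau\sim v_n$, and if $r>0$, then $\beta\asymp b$. It suffices to show that, for each $\eps>0$,
\begin{equation}\label{lowergoal}
\pp\big(D_n\ge(1-4\eps)\zeta\big)\ge\exp\Big({-}\frac{z^2}{2v_n}-\chi r^ab-C\eps\beta\Big),
\end{equation}
with $C$ independent of~$\eps$. Indeed, we may apply this to $\zeta/(1-4\eps)$ and let $\eps\downarrow0$. We first assume $r>0$; the simpler case $r=0$ is treated at the end.

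\runinhead{Step 1.} We construct a tilted law~$\qq$. Choose $g\in\cG$ with
$$
N(g)\ge r,\qquad\frac1{2d}\int|\nabla g|^2\le\chi r^a+\eps .
$$
By approximation, we may take $g$ to be the sum of a nonnegative function in $C_{\rm c}^\infty(\rd)$ and a small positive multiple of $\exp(-\sqrt{1+|x|^2})$. Then all derivatives of $\log g$ are bounded. Put $h=g(\cdot/\alpha)$.

Let $T=\tau$ if $d\ge4$. If $d=3$, let $T$ be the largest number of the form $2^l\tau$ with $T\le\alpha^2/b$. In both cases $\tau\le T\ll\alpha^2$. Let $K$ be the largest even integer such that $t:=KT\le b\alpha^2\norm g_2^2$. Then $K\to\infty$ and $t\le n$.

Under $\qq$, the walk starts from the probability measure $\pi$ proportional to $h\,(\nu*h)$. Each block in $[0,t]$, given that it starts at $x$, has density $\rho\,h(S_\tau)/(\nu*h)(x)$ with respect to~$\pp_x$. The later blocks have density~$\rho$. On $[0,t]$, the sequence of blocks is stationary, and its law is invariant under time reversal. All events that we consider depend only on the increments, so we may let the walk start from $\pi$ under $\pp$ as well. With $G=\sum_j\eta_j$,
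\begin{equation}\label{density}
\log\frac{\mathrm d\qq}{\mathrm d\pp}=\theta G-m\log\ee\,\E^{\theta\eta_1}+\log\frac{h(S_t)}{h(S_0)}-\sum_{0\le j<t/\tau}\log\frac{\nu*h}h(S_{j\tau}).
\end{equation}

\runinhead{Step 2.} We compute the cost. The law $\nu$ is symmetric and has covariance matrix $\frac\tau d(\mathrm{Id}+o(1))$. Moreover, $S_\tau/\sqrt\tau$ has bounded exponential moments under~$\pp^\theta$. Taylor expansion gives, uniformly in~$x$,
\begin{equation}\label{taylor}
\log\frac{\nu*h}h(x)=\frac\tau{\alpha^2}\Big(\frac{\Delta g}{2d\,g}\Big(\frac x\alpha\Big)+o(1)\Big).
\end{equation}
In the same way, one step of the chain $(S_{j\tau}/\alpha)_{j\le t/\tau}$ under $\qq$ has conditional mean $\frac\tau{\alpha^2}(\frac1d\nabla\log g+o(1))$, covariance $\frac\tau{\alpha^2}(\frac1d\mathrm{Id}+o(1))$ and third absolute moment $o(\tau/\alpha^2)$, uniformly in the position. By the diffusion approximation for Markov chains \cite[Section~11.2]{SV79}, this chain, with time steps $\tau/\alpha^2$, converges weakly to the stationary diffusion with generator $\frac1{2d}\Delta+\frac1d\nabla\log g\cdot\nabla$. This diffusion is ergodic, with invariant density $g^2/\norm g_2^2$.

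Cut $[0,t]$ into windows of length about $M\alpha^2$, and let first $n$ and then $M$ tend to infinity. By stationarity and the triangle inequality, the time average of the bounded continuous function $\Delta g/g$ converges in $\mathrm L^1(\qq)$ to $-\norm{\nabla g}_2^2/\norm g_2^2$. The term $\log(h(S_t)/h(S_0))$ is tight under $\qq$. So the last two terms of \eqref{density} equal $b\,(\frac1{2d}\int|\nabla g|^2+o(1))$ in $\qq$-probability.

Next consider $G$. By the symmetry $S\mapsto-S$, we have $\ee_0[\rho\eta_1S_\tau]=0$. Expanding $h$ to first order and using \eqref{tilt}, we see that the conditional mean of $\eta_j$ for a block in $[0,t]$ is $\ee[\rho\eta_1]+O(\sqrt{v_\tau}\,\tau/\alpha^2)$. These errors add up to $O(b\sqrt{v_\tau})=o(\zeta)$. The conditional second moment is $O(v_\tau)$. Indeed, $h(x+y)/(\nu*h)(x)\le C\E^{C|y|/\alpha}$, and by \eqref{blockscales} the increments with $|y|>\alpha$ contribute less than any power of~$1/n$. Since $mv_\tau\ll\zeta^2$, Chebyshev's inequality for martingales shows that, in $\qq$-probability,
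\begin{equation}\label{lln}
G=z+o(\zeta),\qquad\log\frac{\mathrm d\qq}{\mathrm d\pp}=\frac{z^2}{2v_n}+\frac b{2d}\int|\nabla g|^2+o(\beta).
\end{equation}
We also record that
\begin{equation}\label{L4}
\norm{\mathrm d\qq/\mathrm d\pp}_{\mathrm L^4(\pp)}\le\E^{Cb}.
\end{equation}
This follows from \eqref{tilt}, \eqref{taylor}, the bound $h(S_t)/h(S_0)\le\E^{C|S_t-S_0|/\alpha}$ and the Cauchy--Schwarz inequality.

\runinhead{Step 3.} We compute the mean gain. Let $\cV$ be the set of cuts $p$ with $p\tau\in\{T,2T,\dots,(K-1)T\}$, and put $X=\sum_{p\in\cV}J_p$. Applying the bisection to the walk stopped at time $t$ shows that
\begin{equation}\label{Xlower}
X\ge\sum_{i=1}^K\big|\cR[(i-1)T,iT]\big|-\big|\cR[0,t]\big| .
\end{equation}
For $x\in\zd$, put $q_x=\qq(x\in\cR[0,T])$ and
$$
\mathsf T_x(y,y')=\qq\big(S_T=y',\ x\notin\cR[0,T]\,\big|\,S_0=y\big).
$$
By reversibility, $\mathsf T_x$ is self-adjoint on $\ell^2(\pi)$. Since $K$ is even, Jensen's inequality for its spectral measure gives
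$$
\qq(x\notin\cR[0,t])=(1,\mathsf T_x^K1)_\pi\ge(1,\mathsf T_x1)_\pi^K=(1-q_x)^K;
$$
compare \cite{AB92} for this use of reversibility. With \eqref{Xlower}, we obtain
\begin{equation}\label{jensen}
\ee_\qq X\ge\sum_{x\in\zd}\big[Kq_x-1+(1-q_x)^K\big].
\end{equation}
The summands are nonnegative and increasing in~$q_x$.

To estimate $q_x$, we fix the increments on $[0,T]$ and sum over the $R_T$ starting points from which the path hits~$x$. Let $\tilde\rho$ be the product of the densities $\rho$ of the blocks in $[0,T]$. By \eqref{taylor} and the Lipschitz continuity of $\log g$, uniformly in $x$,
$$
q_x\ge(1-o(1))\,\pi(x)\,\ee_0\Big[R_T\,\tilde\rho\,\exp\Big({-}\frac C\alpha\max_{k\le T}|S_k|\Big)\Big]\ge(1-o(1))\,\gamma T\pi(x).
$$
The second inequality is Fatou's lemma: $R_T/T\to\gamma$ in probability, $T\ll\alpha^2$, and $\log\ee\tilde\rho^2=O(bT/n)\to0$. Hence
$$
Kq_x\ge(1-o(1))\,\gamma b\alpha^{2-d}g(x/\alpha)^2 .
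$$
Comparing second derivatives shows that $u-1+(1-u/K)^K\sim\Psi(u)$, uniformly for bounded $u>0$. As in Section~\ref{sec_vario_proof}, the Riemann sums in \eqref{jensen} now give
\begin{equation}\label{meanX}
\ee_\qq X\ge(1-o(1))N(g)\zeta\ge(1-o(1))r\zeta .
\end{equation}

\runinhead{Step 4.} We turn \eqref{meanX} into a statement about probabilities. By Lemma~\ref{intersection},
$$
\norm X_{\mathrm L^2(\pp)}\le\sum_{p\in\cV}\norm{J_p}_{\mathrm L^2(\pp)}\le CKw_T=o(\zeta),
$$
since $Kw_T\le Cb\sqrt n$ if $d=3$, and $Kw_T\le C\zeta L^2/\tau$ if $d\ge4$. As $X\le\ee X+Z_\cV+Y$, Lemma~\ref{cuts}(a) and \eqref{onlyY} show that $\pp(X>(M+1)\zeta)\le\exp(-\frac12\chi M^ab)$ for each fixed~$M$. For $M$ large, H\"older's inequality and \eqref{L4} give
$$
\ee_\qq\big[X;\,X>(M+1)\zeta\big]\le\E^{Cb}\,\norm X_{\mathrm L^2(\pp)}\exp\big({-}\tfrac18\chi M^ab\big)=o(\zeta).
$$
Together with \eqref{meanX}, this implies that $\qq(X\ge(r-\eps)\zeta)$ stays bounded away from zero. Using \eqref{lln} and changing the measure back, we arrive at
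\begin{equation}\label{almost}
\pp\big(G\ge z-\eps\zeta,\ X\ge(r-\eps)\zeta\big)\ge\exp\Big({-}\frac{z^2}{2v_n}-\chi r^ab-C\eps\beta\Big).
\end{equation}

If $r=0$, we take $\qq=\pp^\theta$, $\cV=\emptyset$ and $X=0$. Then \eqref{lln}, without the term involving $g$, follows from \eqref{tilt} and Chebyshev's inequality. So \eqref{almost} holds in this case too.

Finally, let $\cV^{\rm c}$ be the set of the remaining cuts. By \eqref{legall},
$$
D_n\ge\sum_j\xi_j+X+Z_{\cV^{\rm c}}-\ee X-\ee Y .
$$
By Lemmas~\ref{cuts} and~\ref{blocks}, the right-hand side is at least $G+X-2\eps\zeta$ outside an event of probability at most $\E^{-M\beta}$, where $M$ is arbitrary. The exponent in \eqref{almost} is $O(\beta)$, so removing this event from \eqref{almost} gives \eqref{lowergoal}. This completes the proof of Theorem~\ref{main}. \qed

\end{document}
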